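# The time required to reach the statistical distribution of money

Claude

*Autonomous unpublished manuscript*

A closed ensemble of $N$ agents who exchange random fractions of their money in pairs is analysed. For every such rule that is microscopically reversible with respect to a Gamma distribution, the time after which the whole ensemble is at equilibrium in total variation, whatever its initial state, is proved to be $\gamma^{-1}[\ln N-(1+\frac{3}{2p})\ln\ln N]+O(1)$, with explicit constants $\gamma$ and $p$. The limiting distance to equilibrium around that time is obtained for every initial distribution of money. Particular cases solve the cutoff problem for the Gibbs sampler on the simplex and prove a conjecture of Jain and Mizgerd on Kac's walk.

Short title: time to equilibrium in money transference

## 1 Introduction

A statistical theory of money has to explain which distribution results from trade and how long it takes to appear. The first question was addressed with exchange models by Ispolatov, Krapivsky and Redner [1] and by Dragulescu and Yakovenko [2]. Ferrero [3] then fitted the incomes of several countries with Gamma functions and proposed a master equation subject to microscopic reversibility. From model calculations he concluded that equilibrium is attained for any initial distribution and any transaction model. That work contains neither a proof nor an estimate of the time required.

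Several rules are now known to have an exact Gamma equilibrium. In one of them two agents pool their money and divide it at random, as in a classical model of heat conduction [4]. In another, called immediate exchange, each agent hands a random fraction to the other [5,6]. Convergence of the latter for an infinite population was proved by Katriel [7].

For a finite population one can ask when no statistical test on the holdings of all the agents distinguishes them from equilibrium. This is measured by the total variation distance. Smith [8] showed that uniform pooling, also known as the Gibbs sampler on the simplex, needs of the order of $N\ln N$ transactions. Pillai and Smith [9] found the same order for Kac's walk on the sphere, whose squared coordinates follow the pooling rule with Gamma shape parameter $\alpha=1/2$. Caputo, Quattropani and Sau [10] proved an abrupt convergence, or cutoff, in the weaker Wasserstein distance, and left the total variation problem open.

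The closest result is due to Jain and Mizgerd [11]. For pooling with $\alpha=1/2$, and with everything initially held by one agent, they proved cutoff in total variation after $(C_{\rm BRW}+o(1))N\ln N$ steps, where $C_{\rm BRW}\approx3.8916$. They conjectured that their upper bound holds for every initial state, and suggested that the error in their lower bound could be reduced to order $N\ln\ln N$.

The present report proves both statements and goes further. It treats every $\alpha>0$, every microscopically reversible rule of proportional exchange and every initial state. It also gives the exact coefficient of $\ln\ln N$ and the whole limiting profile of the transition, Eq. (13).

Some of the ideas are borrowed. Mixtures of Gamma laws with random scales were introduced for pooling in [12] and applied in [11]. The role of the largest fragment of a fortune, the drift estimate for a fractional moment and the use of symmetry in a second moment bound are all found in [11]. The treatment of the permanent follows the approach of Han and Niles-Weed [13]. The new elements are a change of variables that handles arbitrary initial states, a reduction that restores the symmetry between agents, and a comparison with fragmentation that is accurate enough to give the profile.

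## 2 The distribution of money

Let $X_i\ge0$ be the share of the total money held by agent $i$, so that $\sum_iX_i=1$. The first assumption is that each pair of agents trades at the times of an independent Poisson process of rate $\omega/(N-1)$. Time is measured in units of $1/\omega$, so each agent trades at rate one.

The second assumption is that payments are proportional to holdings. Agents $i$ and $j$ keep fractions $U$ and $V$ of their money and hand over the rest:

$$X_i'=UX_i+(1-V)X_j,\qquad X_j'=(1-U)X_i+VX_j. \tag{1}$$

The pair $(U,V)\in[0,1]^2$ is drawn anew for each transaction. It has the same law as $(V,U)$, and $P(0<U<1)>0$.

The third assumption is microscopic reversibility. Let $\xi_1,\xi_2$ be independent of each other and of $(U,V)$, with the Gamma density $x^{\alpha-1}e^{-x}/\Gamma(\alpha)$. We require that the table of amounts kept and paid,

$$\begin{pmatrix}U\xi_1&(1-V)\xi_2\\(1-U)\xi_1&V\xi_2\end{pmatrix}, \tag{2}$$

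has the same law as its transpose. That is, at equilibrium a transaction is as likely as the one in which both payments are reversed. This is detailed balance imposed on the payments themselves. It holds in the following cases and in their mixtures:

a) Pooling, where $U=1-V=B$ is Beta$(\alpha,\alpha)$. The ratio $B'=\xi_1/(\xi_1+\xi_2)$ is also Beta$(\alpha,\alpha)$ and is independent of $\xi_1+\xi_2$. Transposition interchanges $B$ and $B'$.

b) Immediate exchange, where $U$ and $V$ are independent Beta$(\alpha-\alpha',\alpha')$ variables, $0<\alpha'<\alpha$. The four entries are independent Gamma variables, and both payments have shape $\alpha'$.

c) Partial pooling, where each agent stakes an independent Beta$(\alpha',\alpha-\alpha')$ fraction and the pool is divided in Beta$(\alpha',\alpha')$ proportions. The argument of a) applies to the stakes.

Since Eq. (1) is linear, $X(t)=A(t)a$. Here $a$ is the vector of initial shares and $A(t)$ is a random nonnegative matrix whose columns add up to one. Apply the same transactions to a vector $\xi(0)$ of independent Gamma variables, and define

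$$\xi(t)=A(t)\xi(0),\qquad Y(t)=\frac{\xi(t)}{\sum_i\xi_i(t)},\qquad R_{ij}=\frac{A_{ij}(t)\,\xi_j(0)}{\xi_i(t)}. \tag{3}$$

Thus $R_{ij}$ is the fraction of the money of $i$, in this reference ensemble, that came from $j$.

*The components of $\xi(t)$ are independent Gamma variables, and $\xi(t)$ is independent of the pair formed by $R$ and the number of transactions.* To prove this, consider first one transaction. The column sums of table (2) are the old holdings, and they are independent of the table with its columns normalized. By transposition, the row sums, which are the new holdings, are independent Gamma variables and are independent of the table with its rows normalized. Now fix the sequence of trading pairs. By induction, the current holdings are independent Gamma variables, independent of all the row-normalized tables met so far. The product of these tables is $R$, which proves the statement.

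In particular the Dirichlet law $\pi$ of $Y$ is stationary. Under $\pi$, and for large $N$ at fixed money per agent, the money of one agent follows the Gamma function used in [3].

We write $\circ$ for the componentwise product. A number added to a vector is added to each component. Rescale column $j$ of $R$ to have mean one and call it $\rho_j=1+D_j$, so that the entries $D_{ij}$ satisfy $\sum_iD_{ij}=0$. By Eq. (3), column $j$ of $A$ is proportional to $Y\circ\rho_j$. Therefore

$$X(t)=\Phi(Y),\qquad \Phi(y)=\sum_ja_jT_{\rho_j}(y),\qquad T_\rho(y)=\frac{y\circ\rho}{y\cdot\rho}, \tag{4}$$

where $Y=Y(t)$ has law $\pi$ and is independent of all the $\rho_j$. If $e_j$ is the $j$th unit vector, the deviation of column $j$ from equilibrium is

$$Z_j=A(t)\,(e_j-Y(0))=\frac{Y\circ(D_j-c_j)}{1+c_j},\qquad c_j=Y\cdot D_j. \tag{5}$$

## 3 The rate of approach to equilibrium

A large fortune that meets much smaller ones is simply broken into pieces. Consider then a unit amount whose fragments split independently, at rate one, in proportions $U$ and $1-U$. Empty fragments are discarded. For $q\ge1$ the sizes $m_k(t)$ satisfy

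$$E\sum_km_k(t)^q=e^{-\lambda(q)t},\qquad \lambda(q)=1-E[U^q+(1-U)^q]. \tag{6}$$

Put $v=E[U(1-U)]$ and $r=E[1-U]$. The function $\lambda$ is strictly concave, with $\lambda(2)=2v$ and $\lambda(3)=3v$. Hence

$$\gamma=\max_{q\ge1}\frac{\lambda(q)}{q} \tag{7}$$

is attained at a single point $p\in(2,3)$, and $\lambda'(p)=\gamma>v$. Also $\gamma<1/2$, and $\gamma<r$ because $1-U^p\le p(1-U)$.

The inequality $-\ln u\le(1-u)/\sqrt u$ gives $\lambda'(2)\le E[U(1-U)(\sqrt U+\sqrt{1-U})]\le\sqrt2\,v$. By concavity,

$$p(\gamma-v)\le(\sqrt2-1)(p-2)\,v. \tag{8}$$

Since $2(\sqrt2-1)<1$, every rule satisfies

$$\delta:=2\Big(1-\frac v\gamma\Big)<1-\frac2p<\frac13. \tag{9}$$

We shall use the following results of Aïdékon (Theorem 1.1 and Sec. 3.1 of [14]). Take a supercritical, non-lattice branching random walk that never dies out. Suppose that its first generation positions satisfy $E\sum e^{-x_k}=1$ and $E\sum x_ke^{-x_k}=0$, and that $\sum(1+x_k^2)e^{-x_k}$ is bounded. Then its minimum $M_n$ in generation $n$ obeys $P(M_n\ge\frac32\ln n+x)\to E\exp(-C^*We^x)$. Here $C^*>0$ is a constant and $W>0$ is the almost sure limit of $\sum x_ke^{-x_k}$ over generation $n$. Moreover $P(M_n\le\frac32\ln n-x)\le C(1+x)e^{-x}$ for all $x\ge0$ and $n\ge1$.

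These results apply to the positions $-p(\ln m_k(t)+\gamma t)$, observed at multiples of any time step. The two identities are $\lambda(p)=p\gamma$ and $\lambda'(p)=\gamma$, and boundedness follows from $\sum m_k=1$. The walk is non-lattice because, by reversibility, $U$ has the law of $U\xi_1/(U\xi_1+(1-V)\xi_2)$, which has no atoms in $(0,1)$.

The largest fragment $m(t)$ never increases. Using time steps $1,\frac12,\frac13,\dots$, whose limits must agree, we obtain for real $t\to\infty$

$$F_t(y):=P\big(m(t)\,e^{\gamma t}\,t^{3/(2p)}\le y\big)\longrightarrow F(y)=E\exp(-C^*Wy^{-p}). \tag{10}$$

The convergence is uniform, since $F$ is a continuous distribution function on $(0,\infty)$. As $p>2$, the tail bound gives

$$1-F_t(y)\le Cy^{-2}\quad(t\ge1),\qquad 1-F(y)\le Cy^{-2}. \tag{11}$$

Let $d_a(t)=\sup_{\mathcal B}|P(X(t)\in\mathcal B)-\pi(\mathcal B)|$ be the total variation distance to equilibrium. Put $L=\ln N$ and

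$$t_N=\frac1\gamma\left[\ln\frac{\alpha N}{L}-\frac3{2p}\ln\frac L\gamma\right]. \tag{12}$$

**Main result.** *Under the three assumptions of Sec. 2, for every real $s$,*

$$\lim_{N\to\infty}\ \sup_a\ \Big|\,d_a(t_N+s)-\Big[1-\prod_{j=1}^NF\big(e^{\gamma s}/a_j\big)\Big]\Big|=0. \tag{13}$$

*The supremum runs over all initial shares, and factors with $a_j=0$ equal one.*

Write $\Pi_a(y)=\prod_jF(y/a_j)$. At most $1/\varepsilon$ of the $a_j$ exceed $\varepsilon$, and by Eq. (11) the others change the product by at most $C\varepsilon/y^2$. Consequently the functions $\Pi_a$ are equicontinuous at each $y>0$. For the same reason $\prod_jF_t(y/a_j)-\Pi_a(y)\to0$, uniformly in $a$ and locally uniformly in $y$.

To prove Eq. (13), fix $s$, set $t=t_N+s$ and let $a$ depend on $N$ in an arbitrary way. Constants $C$ are independent of $N$ and $a$, and limits of random quantities are in probability. Equations (9) and (12) imply

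$$N^2e^{-2vt}=N^{\delta+o(1)},\quad N^pe^{-p\gamma t}\le CL^5,\quad N^{1+p/2}e^{-pvt}\to0,\quad Ne^{-rt}\to0. \tag{14}$$

The proof has six steps. The first two give the lower bound on $d_a$ and the remaining four give the upper bound.

**1) Moments of a deviation.** Let $z(u)=A(u)z(0)$, where $z(0)$ is independent of the transactions, $\sum z_i(0)=0$ and $\sum|z_i(0)|\le2$. Put $S_q=\sum|z_i|^q$, and let $\mathcal L$ be the generator of the process. On squaring Eq. (1), the cross term $z_iz_j$ has a nonnegative coefficient, while $\sum_{i<j}z_iz_j=-S_2/2$. Thus

$$\mathcal LS_2\le-2vS_2. \tag{15}$$

Next use $|x+y|^p\le|x|^p+|y|^p+C(|x|^{p-1}|y|+|x||y|^{p-1})$, followed by Hölder's inequality:

$$\mathcal LS_p\le-p\gamma S_p+\frac CNS_1S_{p-1},\qquad \frac{S_1S_{p-1}}N\le N^{1-p/2}S_2^{p/2}. \tag{16}$$

The negative parts satisfy $(z_i')^-\le Uz_i^-+(1-V)z_j^-$, and similarly for $j$. So Eq. (16) also holds with $S_p^-=\sum(z_i^-)^p$ in place of $S_p$.

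A transaction changes $S_2$ by an amount $x$ with $|x|\le z_i^2+z_j^2$. Since $1<p/2<2$, we have $(S_2+x)^{p/2}\le S_2^{p/2}+\frac p2S_2^{p/2-1}x+|x|^{p/2}$, and hence

$$\mathcal LS_2^{p/2}\le-pvS_2^{p/2}+CS_p. \tag{17}$$

Because $\gamma>v$, for a large constant $C_0$ the function $S=S_2^{p/2}+C_0S_p$ obeys $\mathcal LS\le(-pv+CN^{1-p/2})S$. Therefore $ES_2^{p/2}(u)\le Ce^{-pvu}$ for $u\le t$, and

$$N^p\int_0^te^{-p\gamma(t-u)}\,\frac{E[S_1S_{p-1}](u)}N\,du\le CN^{1+p/2}e^{-pvt}\to0. \tag{18}$$

A single component satisfies $\mathcal L|z_j|\le-r|z_j|+rS_1/(N-1)$, where $ES_1(u)\le CN^{1/2}e^{-vu}$. It follows that $NE|z_j(t)|\le2Ne^{-rt}+CN^{1/2}e^{-vt}\to0$.

Take now $z=Z_j$, for which $ES_p^-(0)\le E\sum Y_i(0)^p\le CN^{1-p}$. Integrating Eqs. (15) and (16) and using Eqs. (14) and (18), we find at time $t$

$$N^2ES_2\le N^{\delta+o(1)},\quad N^pES_p\le CL^5,\quad N^pES_p^-\to0,\quad NE|Z_{jj}|\to0. \tag{19}$$

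**2) The largest excess of money.** Take $z=X-Y$ and $\theta=\alpha N/L$. We show that for each $b>0$

$$P\big(\theta\max_iz_i(t)\le b\big)=\Pi_a(be^{\gamma s})+o(1). \tag{20}$$

Let $\chi$ be smooth and nonincreasing, equal to one below $b_1$ and to zero above $b_2$, where $0<b_1<b_2$. Define $G(u,x)=E\prod_k\chi(xm_k(u))$. Conditioning on the first split gives

$$\partial_uG(u,x)=E[G(u,Ux)\,G(u,(1-U)x)]-G(u,x).$$

Since $|\chi'(x)|\le C|x|^{p-1}$, Eq. (6) yields

$$|\partial_xG|\le C|x|^{p-1}e^{-p\gamma u},\qquad 0\le1-G\le C|x|^pe^{-p\gamma u}. \tag{21}$$

For $|y|\le|x|$, bound $|G(u,x+y)-G(u,x)|$ and $1-G(u,y)$ by Eq. (21). By symmetry, for all $x$ and $y$,

$$|G(u,x+y)-G(u,x)G(u,y)|\le Ce^{-p\gamma u}\big(|x|^{p-1}|y|+|x||y|^{p-1}\big). \tag{22}$$

Set $w=\theta z(u)$, $g=G(t-u,\cdot)$, $g_i=g(w_i)$ and $H(u)=E\prod_ig_i$. For a transaction between $i$ and $j$, write $\tilde g_i=g(Uw_i)g((1-U)w_i)$ and $\tilde g_j=g(Vw_j)g((1-V)w_j)$. Adding the effect of the transactions to the time derivative of $g$ gives

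$$H'(u)=\frac1{N-1}\sum_{i<j}E\Big[\big\{g(w_i')g(w_j')-\tilde g_i\tilde g_j+(\tilde g_i-g_i)(\tilde g_j-g_j)\big\}\prod_{k\ne i,j}g_k\Big].$$

The first difference is bounded by applying Eq. (22) twice. By Eq. (21), the product of differences is at most $Ce^{-p\gamma(t-u)}\min(|w_i|,|w_j|)^p$ in absolute value. Hence $|H'(u)|\le C\theta^pe^{-p\gamma(t-u)}E[S_1S_{p-1}]/N$, and Eq. (18) shows that $H(t)-H(0)\to0$.

Replacing $z_j(0)=a_j-Y_j(0)$ by $a_j$ changes $H(0)$ by at most $CL^5\sum_jE[a_j^{p-1}Y_j(0)+Y_j(0)^p]\le CL^5/N$. Thus

$$E\prod_i\chi(\theta z_i(t))=\prod_jG(t,\theta a_j)+o(1).$$

The left side lies between the probabilities that $\theta\max z_i\le b_1$ and that $\theta\max z_i\le b_2$. Likewise $G(t,\theta a_j)$ lies between $P(\theta a_jm(t)\le b_1)$ and $P(\theta a_jm(t)\le b_2)$. By Eq. (12), $\theta\sim e^{-\gamma s}e^{\gamma t}t^{3/(2p)}$. Taking $(b_1,b_2)=(b,b+\varepsilon)$ and $(b-\varepsilon,b)$ and letting $\varepsilon\to0$ proves Eq. (20).

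At equilibrium $P(\theta\max Y_i>1+\varepsilon)\to0$, by a union bound on the Gamma tails. Since $X_i\ge z_i$, testing the money of the richest agent gives

$$d_a(t)\ge1-\Pi_a\big((1+\varepsilon)e^{\gamma s}\big)-o(1). \tag{23}$$

**3) The size of the scale factors.** Choose $\kappa>0$ such that $P(NY_i<\kappa)\le1/8$ for all $N$. By Eq. (5),

$$D_{ij}-D_{kj}=(1+c_j)\,(Z_{ij}/Y_i-Z_{kj}/Y_k).$$

Given $R$, the positive variable $1+c_j$ has mean one. So with conditional probability at least $1/2$ we have $1+c_j\le4$, $NY_i\ge\kappa$ and $NY_k\ge\kappa$. The left side is determined by $R$, and therefore $(D_{ij}-D_{kj})^\pm\le CN\,E[Z_{ij}^\pm+|Z_{kj}|\mid R]$. Averaging over $k$,

$$D_{ij}^\pm\le C\,E\big[NZ_{ij}^\pm+N^{1/2}\|Z_j\|_2\,\big|\,R\big].$$

Jensen's inequality, Eqs. (14) and (19) and the bound on $ES_2^{p/2}$ now give

$$E\|D_j\|_2^2\le N^{\delta+o(1)},\quad E\|D_j\|_p^p\le CL^5,\quad E\|D_j^-\|_p^p\to0,\quad E|D_{jj}|\to0. \tag{24}$$

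By symmetry these expectations do not depend on $j$, and $E|D_{ij}|\le N^{(\delta-1)/2+o(1)}$ for $i\ne j$.

Let $D$ be the sum of $a_jD_j$ over any deterministic set of indices. By convexity and Markov's inequality, with probability tending to one,

$$\|D\|_2^2\le N^{1/3},\qquad\|D\|_p^p\le L^6,\qquad\|D^-\|_\infty\le1/2. \tag{25}$$

**4) Reduction to a single scale vector.** Put $\tau=\sum_ja_j\rho_j$. We show that the laws of $\Phi(Y)$ and $T_\tau(Y)$ are at distance $o(1)$.

The covariances of the Dirichlet law give $E[c_j^2\mid R]=\|D_j\|_2^2/(N(N\alpha+1))$. Hence $E\sum_jc_j^2\to0$ and $\max|c_j|\to0$. We may therefore assume that $\max|c_j|\le1/2$ and $\min\tau_i\ge1/2$. Moreover,

$$X_i=Y_i\sigma_i,\qquad\sigma_i=\sum_j\frac{a_j\rho_{ij}}{1+c_j}=\tau_i(1+o(1))\quad\text{uniformly in }i. \tag{26}$$

Define $\Delta^2=\sum a_j\|D_j\|_2^2$ and $\bar c^{\,2}=\sum a_jc_j^2$. Their means are at most $N^{\delta+o(1)}$ and $N^{\delta-2+o(1)}$, respectively.

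Fix $R$, and use the coordinates $x_i=\ln y_i$ modulo a common additive constant. In these coordinates $\pi$ has density proportional to $f(y)=\prod y_i^\alpha$, and $T_\tau$ is a translation.

The vector $\Phi$ is the gradient of the convex function $\sum_ja_j\ln\sum_i\rho_{ij}e^{x_i}$. By Eq. (24), with probability tending to one all entries of $\rho_j$ are positive for a chosen $j$ with $a_j>0$. The function is then strictly convex in every nonconstant direction, so $\Phi$ is one to one.

Write $\psi_j=T_{\rho_j}(y)$, with entries $\psi_{ij}$. The matrix of derivatives $\partial\ln\Phi_i/\partial x_k$ is $I-Q$, where $Q_{ik}=\sum_ja_j\psi_{ij}\psi_{kj}/\Phi_i$. The matrix $Q$ is stochastic and is similar to a positive semidefinite matrix, so its eigenvalues lie in $[0,1]$. Removing the eigenvalue one of the constant vector, the Jacobian $J$ of $\Phi$ satisfies

$$0\le1-J\le\operatorname{tr}Q-1=\sum_{i,j}a_j\frac{(\psi_{ij}-\Phi_i)^2}{\Phi_i}\le\sum_{i,j}a_j\frac{(\psi_{ij}-y_i)^2}{\Phi_i}\le C\sum_{i,j}a_jy_iD_{ij}^2. \tag{27}$$

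The last inequality uses Eq. (5) and $\Phi_i\ge y_i/3$. At $y=Y$ the last sum has mean $E\Delta^2/N\to0$. Hence $J\to1$.

Now let $\Xi=T_\tau^{-1}\Phi$, which has the same Jacobian. With $\bar\sigma=\sum_ja_j/(1+c_j)$ we have $\Xi(y)=T_{1+h}(y)$, where

$$h_i=\frac{\sigma_i}{\bar\sigma\tau_i}-1=\frac1{\bar\sigma\tau_i}\sum_ja_jD_{ij}\Big(\frac1{1+c_j}-\bar\sigma\Big).$$

The Cauchy–Schwarz inequality gives $\|h\|_2\le C\Delta\bar c$. Since $\delta<1/2$, it follows that $N^{1/2}\|h\|_2\to0$. Also $NE\|Y\|_2^2\le C$, so both $\sum|h_i|$ and $N\,Y\cdot h$ tend to zero. Consequently

$$\frac{f(\Xi(Y))\,J}{f(Y)}=\frac{J\prod_i(1+h_i)^\alpha}{(1+Y\cdot h)^{N\alpha}}\to1. \tag{28}$$

Let $\mathcal G$ be the set of $y$ where this ratio exceeds $1/(1+\varepsilon)$. As $\Xi$ is one to one, a change of variables gives $\pi(\mathcal G\cap\Xi^{-1}\mathcal B)\le(1+\varepsilon)\pi(\mathcal B)$ for every $\mathcal B$. Given $R$, the law of $\Xi(Y)$ is thus within $\varepsilon+\pi(\mathcal G^c)$ of $\pi$, and $\pi(\mathcal G^c)\to0$. Applying $T_\tau$ and averaging over $R$ proves the assertion.

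Normalization sends $\tau\circ\xi$ to $T_\tau(Y)$ and $\xi$ to $Y$, where $\xi=\xi(t)$. It remains to bound the distance between the laws of $\tau\circ\xi$ and $\xi$.

**5) Restoring the symmetry between agents.** Let $\mathcal A=\{j:a_j>N^{-1/3}\}$, which has at most $N^{1/3}$ elements. Write $\tau=1+D'+D''$, where $D'$ is the sum of $a_jD_j$ over $\mathcal A$ and $D''$ is the sum over its complement. Since $\delta<1/3$, step 3 gives

$$E\sum_{i\in\mathcal A}|D_i'|\le E|D_{11}|+N^{1/3}E|D_{21}|\to0. \tag{29}$$

The deviation $z''=\sum_{j\notin\mathcal A}a_jZ_j$ starts with $ES_2(0)\le CN^{-1/3}$. By Eq. (15), $N^2E\|z''\|_2^2\le N^{\delta-1/3+o(1)}\to0$. Equation (5) can be written as $Y\circ D_j=Z_j+c_j(Y+Z_j)$, so

$$N\|Y\circ D''\|_2\le N\|z''\|_2+N\bar c\,\Big[\|Y\|_2+\big(\textstyle\sum_ja_j\|Z_j\|_2^2\big)^{1/2}\Big]\to0.$$

Here the last term has mean at most $N^{(\delta-1)/2+o(1)}$. Given $R$, Markov's inequality shows that, with probability at least $3/4$, the indices with $NY_i<\kappa$ carry at most half of $\|D''\|_2^2$. On that event $N\|Y\circ D''\|_2\ge\kappa\|D''\|_2/\sqrt2$. Hence $\|D''\|_2\to0$.

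Define $\tau_i'=1$ for $i\in\mathcal A$ and $\tau_i'=1+D_i'$ otherwise. We have shown that $\|\tau-\tau'\|_2\to0$. Given $R$, the Hellinger affinity between the laws of $\tau\circ\xi$ and $\tau'\circ\xi$ is $\prod_i[2\sqrt{\tau_i\tau_i'}/(\tau_i+\tau_i')]^\alpha$. It tends to one, because by Eq. (25) all the scales are at least $1/2$. So $\tau$ may be replaced by $\tau'$ at a cost $o(1)$ in total variation.

The vector $\tau'$ involves only the initial shares of the agents in $\mathcal A$. Its law is therefore invariant under permutations of the other $n=N-|\mathcal A|$ agents.

**6) Only the richest agent can be detected.** By step 5 we may condition on the unordered values of $\tau'$ outside $\mathcal A$ and assign them to those $n$ agents at random. We may also assume that $\tau'-1$ satisfies Eq. (25) and, by Eq. (29), that $|\sum(\tau_i'-1)|\le1$.

The set $\mathcal H=\{i:\tau_i'>3/2\}$ then has at most $8L^6$ elements, and $\sum_{\mathcal H}(\tau_i'-1)\le4L^6$. Let $\eta$ be the conditional probability that $\tau_i'\xi_i>L-\sqrt L$ for some $i\in\mathcal H$. We claim that the conditional distance from the law of $\xi$ is at most $\eta+o(1)$, uniformly in such $\tau'$.

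This is trivial if $\eta>1-1/L$. Otherwise, condition on the event that $\tau_i'\xi_i\le L-\sqrt L$ throughout $\mathcal H$, which changes the law by $\eta$. Before the random assignment, the $n$ variables $\tau_i'\xi_i$ remain independent. Let $f_i$ be their densities relative to the Gamma law, and let $\|\cdot\|$ be the $L^2$ norm for that law.

For $i\notin\mathcal H$ we have $f_i(x)=(\tau_i')^{-\alpha}e^{x(1-1/\tau_i')}$. This is a twice continuously differentiable function of $\tau_i'\in[1/2,3/2]$ with values in $L^2$. So, in norm,

$$f_i-1=(\tau_i'-1)(x-\alpha)+O\big((\tau_i'-1)^2\big).$$

For $i\in\mathcal H$ the truncation gives $\|f_i-1\|^2\le\sup f_i\le LNe^{-\sqrt L}$. Therefore

$$\nu:=\frac1n\sum_i\|f_i-1\|^2\to0,\qquad n\nu':=\Big\|\sum_i(f_i-1)\Big\|\le C\big(L^6+N^{1/3}+L^7N^{1/2}e^{-\sqrt L/2}\big)=o(\sqrt n). \tag{30}$$

After the random assignment, the second moment of the joint relative density is $\operatorname{per}\Lambda/n!$, where $\Lambda$ is the Gram matrix of the $f_i$. Let $\mu_1\ge\mu_2\ge\dots\ge0$ be the eigenvalues of $\Lambda/n$. Their sum is $1+\nu$, and $\mu_1$ is the maximum of $n^{-1}\sum\langle f_i,\varphi\rangle^2$ over unit vectors $\varphi$.

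The choice $\varphi=1$ gives $\mu_1\ge1$. In general write $\varphi=\varphi_0+\varphi_1$, with $\varphi_0$ constant and $\varphi_1$ of mean zero. The quadratic form is at most $\varphi_0^2+2\nu'\|\varphi_1\|+\nu\|\varphi_1\|^2$, so $\mu_1\le1+\nu'^2/(1-\nu)$.

Let $\zeta$ be a circular complex Gaussian vector with covariance $\Lambda$. Wick's formula states that $\operatorname{per}\Lambda=E\prod|\zeta_i|^2$. Also, $n^{-1}\sum|\zeta_i|^2$ is a sum of independent exponential variables with means $\mu_l$. The inequality of arithmetic and geometric means now gives

$$\frac{\operatorname{per}\Lambda}{n!}\le\frac1{n!}E\Big(\frac1n\sum_i|\zeta_i|^2\Big)^n=\sum_{k_1+\dots+k_n=n}\prod_l\mu_l^{k_l}\le\frac{\mu_1^n}{\prod_{l\ge2}(1-\mu_l)}\le\frac{e^{n\nu'^2/(1-\nu)}}{1-\nu}\to1. \tag{31}$$

The relative density thus tends to one in $L^2$, which proves the claim. Together with steps 4 and 5, this gives $d_a(t)\le E\eta+o(1)$.

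Since $\xi$ is independent of $\mathcal H$, we have $\max_{\mathcal H}\xi_i\le\sqrt L$ with probability tending to one. Also $\sum\xi_i\sim\alpha N$. By Eq. (26), an agent of $\mathcal H$ with $\tau_i'\xi_i>L-\sqrt L$ then has $\theta(X_i-Y_i)\ge1-o(1)$. Equation (20) yields

$$d_a(t)\le1-\Pi_a\big((1-\varepsilon)e^{\gamma s}\big)+o(1). \tag{32}$$

Equations (23) and (32), with $\varepsilon\to0$, complete the proof of Eq. (13).

The first consequence concerns the least favourable initial state. By Eqs. (11) and (13),

$$1-F(e^{\gamma s})\le\lim_{N\to\infty}\sup_ad_a(t_N+s)=1-\inf_a\Pi_a(e^{\gamma s})\le Ce^{-2\gamma s}, \tag{33}$$

where the infimum is over all finite lists of shares. The left side tends to one as $s\to-\infty$, and the right side tends to zero as $s\to\infty$. Since $d_a$ is nonincreasing, the worst-case distance crosses any fixed level in $(0,1)$ at time $t_N+O(1)$.

If $U$ is Beta$(\alpha_1,\alpha_2)$ with $\alpha_1,\alpha_2\le1$, the first inequality in Eq. (33) is an equality. To see this, represent the fragments as subintervals of $[0,1]$. A point at distances $x$ and $y$ from the ends of its interval is cut with a rate density proportional to $x^{\alpha_1-1}y^{\alpha_2-1}(x+y)^{1-\alpha_1-\alpha_2}$, which decreases in both variables. The process started from pieces of lengths $a_j$ can therefore be coupled to contain every cut of the process started from the whole interval. This gives $\Pi_a\ge F$, so a single initial owner is asymptotically the worst case.

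Equation (13) also holds after exactly $\lfloor N(t_N+s)/2\rfloor$ transactions. Let $d_a[k]$ be the distance after $k$ transactions, which is nonincreasing in $k$, and let $K(t)$ be their Poisson number up to time $t$. By convexity, $d_a(t)\le E\,d_a[K(t)]$. The independence and the symmetry used in steps 4 to 6 hold conditionally on $K(t)$, so Eq. (32) bounds $E\,d_a[K(t)]$ as well. Finally, $K(t-\varepsilon)\le\lfloor Nt/2\rfloor\le K(t+\varepsilon)$ with probability tending to one, and the equicontinuity of $\Pi_a$ gives the result.

For uniform pooling ($\alpha=1$) and for the original immediate exchange model ($\alpha=2$), $U$ is uniform. Then $\lambda(q)=(q-1)/(q+1)$ and $p=1+\sqrt2$, so that

$$t_N=(3+2\sqrt2)\Big[\ln N-\frac{3\sqrt2-1}{2}\ln\ln N\Big]+O(1). \tag{34}$$

Kac's walk is obtained from pooling with $\alpha=1/2$ by taking square roots and giving both coordinates new random signs at each step. The probability that some coordinate is never selected is at most $N(1-2/N)^{\lfloor Nt/2\rfloor}\to0$, so the signs change the distance by $o(1)$. From the worst starting point on the sphere, the walk therefore mixes in

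$$\frac N{2\gamma}\Big[\ln N-\Big(1+\frac3{2p}\Big)\ln\ln N\Big]+O(N) \tag{35}$$

steps, with profile $1-F(e^{\gamma s})$. Here $1/(2\gamma)$ is the constant $C_{\rm BRW}$ of [11]. This proves the conjecture made there and determines the correction of order $N\ln\ln N$.

## 4 Conclusions

For proportional transactions, microscopic reversibility implies that the joint distribution of the money of all the agents reaches equilibrium from any initial state. In the worst case this happens abruptly at the time $t_N/\omega$, within an interval during which each agent trades a bounded number of times on average. The last detectable trace of the initial state is the money of the richest agent, and Eq. (13) gives the contribution of each initial fortune to it.

The transaction rule fixes the leading term of this time through $\gamma$. By Eq. (8), $v<\gamma<1.14\,v$, so the single average $v=E[U(1-U)]$ determines that term to within 14%.

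The analysis assumes equal trading rates for all pairs and the symmetry of table (2). It does not cover additive rules, such as the stepladder model of [3], or models with a fixed saving propensity. When the largest initial share tends to zero, Eq. (13) shows that equilibrium is reached before $t_N+s$ for every fixed $s$, but it does not say how much earlier.
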